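\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\H{\mathcal H}
\def\M{\mathcal M}
\def\E{\mathcal E}
\def\dist{\mathrm{dist}}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[The iterated logarithm law for teardrop singularities]{The iterated logarithm law for teardrop singularities of Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the blow-up rates of an almost-calibrated Lagrangian mean curvature flow in $\C^2$ at a singular point whose tangent flow is a pair of planes with different Lagrangian angles. With no symmetry assumption, the maximum of the mean curvature is asymptotic to $\sqrt{\log\log(1/(T-t))/(T-t)}$, or to a multiple of $(T-t)^{-k/(k+1)}$ for an integer $k\geq2$, or else it is bounded by none of these powers. In the first two cases the singularity is isolated and is modelled on translating solutions. The first law is attained by flows with arbitrarily small Lagrangian angle.
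\end{abstract}

\maketitle

\section{Introduction}

Neves proved in \cite{neves} that Lagrangian mean curvature flow in $\C^2$ can become singular however small the Lagrangian angle is, and that the tangent flows are then unions of planes. The tangent flow therefore does not show how the singularity forms. That happens at a smaller scale, and the first task is to find this scale. For curves there is a classical answer.

\begin{example}\label{ex}
Let $\gamma_t\subset\C$ be a symmetric, locally convex curve with a small inner loop, moving by curve shortening flow. Angenent and Vel\'azquez \cite{AV} showed that when the loop collapses, at time $T$, the maximal curvature is asymptotic to
$$\sqrt{\frac{\log\log (1/(T-t))}{T-t}}.$$
The Lagrangian flow $\gamma_t\times\R$ has the same rate. It is modelled on the grim reaper, its singular set is a line, and its angle oscillates by more than $\pi$.
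\end{example}

This example is excluded if the flow is almost-calibrated. However, Joyce, Lee, and Tsui \cite{JLT} found translating solutions with arbitrarily small angle. Let $\Gamma(u)$, $u\in\R$, be the graph of the even convex function that is asymptotic to $\tan\vartheta\,|u|$ and has curvature vector $\Gamma^{\bot}$, and let $\theta(u)$ be its tangent angle. Then
\begin{equation}\label{jlt}
(u_1,u_2)\longmapsto\left(\frac{|\Gamma(u_2)|^2-u_1^2}{2}-i\theta(u_2),\;u_1\Gamma(u_2)\right)
\end{equation}
translates with velocity $e_1=(1,0,0,0)$. It works like a zip fastener. Ahead of its tip there are two nearly flat sheets, which cross in the $z_2$-plane and are separated by a gap in the $y_1$ direction. Behind the tip the crossing has been smoothed. After any rescaling, the speed of the tip is the difference of the two angles divided by the gap.

Neves and Tian \cite{NT} asked whether such solutions appear at finite-time singularities. Joyce \cite[Conjecture 3.33]{joyce} proposed a mechanism: a holomorphic teardrop shrinks to a point, so that the tip runs into a place where the gap closes. This paper gives the asymptotics of these singularities.

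We consider smooth, properly immersed Lagrangian mean curvature flows $(L_t)$ in $\C^2$ for which there is a constant $C_1$ such that
\begin{equation*}
(H)\qquad\left\{\begin{aligned}
& L_t\mbox{ is exact,}\\
& \theta\mbox{ takes values in a fixed interval of length }\pi-C_1^{-1},\\
& \H^2(L_t\cap B_R(x))\leq C_1R^2\quad\mbox{for all }x\mbox{ and }R.
\end{aligned}\right.
\end{equation*}

\begin{defi}
A point $(x_0,T)$ is \emph{singular} if the second fundamental form is unbounded in every neighbourhood of it. It is a \emph{teardrop singularity} if moreover some tangent flow consists of two planes of multiplicity one with different Lagrangian angles.
\end{defi}

The two planes necessarily meet along a line (Proposition \ref{centre}). So these are the teardrop singularities of \cite{sz}, one of the two types expected to occur generically \cite{LSS2,sz}.

\begin{thma}
Let $(x_0,T)$ be a teardrop singularity of a flow satisfying $(H)$, and let $\M(t)$ be the maximum of $|H|$ on $L_t\cap\overline B_\rho(x_0)$. For all small $\rho$, exactly one of the following holds as $t\to T$.
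\begin{itemize}
\item[(i)] $\displaystyle\M(t)=(1+o(1))\sqrt{\frac{\log\log(1/(T-t))}{T-t}}$.
\item[(ii)] $\M(t)=(c+o(1))(T-t)^{-k/(k+1)}$ for some $c>0$ and some integer $k\geq2$.
\item[(iii)] $\limsup\,(T-t)^{a}\M(t)=\infty$ for every $a<1$.
\end{itemize}
In cases (i) and (ii), $x_0$ is the only singular point in $\overline B_\rho(x_0)$ at time $T$, and $|A|\leq C\M(t)$ in this ball. Rescaled by $\M(t_i)$ about any points $(x_i,t_i)\to(x_0,T)$ at which $|A|$ is comparable to $\M(t_i)$, the flow subconverges smoothly to a non-flat translating solution of unit speed.

In case (i), and in case (ii) with $k$ odd, the flow has double points arbitrarily close to $(x_0,T)$.
\end{thma}

The law (i) has no free constant. It does not depend on the angle between the planes, and it agrees with the law of Example \ref{ex}, although the tangent flow and the model are different. Case (i) is the nondegenerate one, in which the gap closes transversally. In case (ii) the gap closes to order $k$, and in case (iii) to infinite order. In particular, at a teardrop singularity of an embedded flow the mean curvature cannot be $o((T-t)^{-2/3})$.

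The next result shows that the first law does occur.

\begin{thmb}
For every $\varepsilon>0$ there is a flow of immersed Lagrangian planes in $\C^2$ which satisfies $(H)$, has $|\theta|<\varepsilon$, and develops at its first singular time a teardrop singularity obeying law (i).
\end{thmb}

The closest earlier work is due to Lotay, Schulze, and Sz\'ekelyhidi \cite{LSS1}. They proved that ancient solutions whose blow-down is a pair of planes meeting along a line are translators, and such translators are classified in \cite{class}. They also isolated the mode $x_1\theta$ of the height function, which is the mode responsible for (i). Sz\'ekelyhidi \cite{sz} defined nondegenerate teardrop singularities and showed that embedded flows do not have them. These papers give no rates, and we do not use their results. Precise rates were obtained by Stolarski and Su \cite{SS} for certain symmetric flows in dimension at least three, whose singularity models are special Lagrangian.

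We borrow two ideas. The use of a primitive of the Liouville form to separate sheets comes from \cite{neves}, and the dichotomy between neutral and decaying modes is modelled on \cite{MZ}. The main difficulty is that the tip lies far outside every parabolic neighbourhood of the singular point. It affects that neighbourhood only through an exponentially small tail, and this tail decides the rate. We bound the tail from above with barriers, and from below by comparing the monotonicity formulas for $1$ and for $\theta^2$.

Section \ref{basic} contains notation and three general lemmas. In Section \ref{crossing} we show that two crossing sheets can interact only at one computable time. In Section \ref{flat} we estimate the curvature of the sheets before that time and study the tip. Theorem A is proved in Section \ref{main} and Theorem B in Section \ref{example}.

\subsection{Open questions}
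We do not construct flows of type (ii), and we cannot exclude (iii). It would be especially interesting to realize $k=2$ by a flow that stays embedded until the singular time. Theorem A leaves room for this, against the expectation recorded in \cite{sz}.

The proof of Theorem B uses reflection symmetries to keep the two angles apart. We do not show that law (i) survives perturbations which break these symmetries.

\section{Definitions and basic identities}\label{basic}

We write $z_j=x_j+iy_j$, and $J$, $\omega$, $\Omega$ for the standard structures on $\C^2$. On a Lagrangian, $\Omega=e^{i\theta}\mathrm{vol}$ and $H=J\nabla\theta$. A \emph{solution} is a flow satisfying $(H)$, parametrized so that its velocity is $H$, with $|\theta|\leq\pi$. In a sequence of solutions $C_1$ is fixed. The angle $\theta$ and the coordinate functions satisfy the heat equation.

By exactness there is a function $\beta$ with $d\beta=\omega(x,\cdot)$ on $L_t$ and $\partial_t\beta=\omega(x,H)-2\theta$. For $z\in\C^2$ put $\beta_z=\beta-\omega(z,x)$. Then
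\begin{equation}\label{beta}
|\nabla\beta_z|=|(x-z)^{\bot}|,\qquad \partial_t\beta_z=\omega(x-z,H)-2\theta.
\end{equation}
When a piece of $L_t$ is a graph $y=\nabla f(x)$ in unitary coordinates centred at $z$, we fix the constant in $f$ by $\beta_z=x\cdot\nabla f-2f$. If the coordinates do not depend on time, then $\partial_tf=\theta$.

Let $\Phi_{z,t_0}$ be the backwards heat kernel and $\Phi=\Phi_{0,0}$. We call $\int_{L_t}\Phi_{z,t_0}$ a \emph{Gaussian ratio}. For $\phi$ of polynomial growth, Huisken's formula \cite{huisken,ecker} reads
\begin{equation}\label{mono}
\frac{d}{dt}\int_{L_t}\phi\,\Phi=\int_{L_t}\Big((\partial_t-\Delta)\phi-\phi\Big|H+\frac{x^{\bot}}{2|t|}\Big|^2\Big)\Phi .
\end{equation}

Smooth convergence always means convergence as immersions. We use White's theorem \cite{white}: a flow which is proper in a ball, and whose Gaussian ratios there are close to one, has bounded curvature in a smaller ball. If the initial curvature is bounded, the bound holds up to the initial time \cite{CY}. In particular, convergence to a plane of multiplicity one is smooth up to the final time. Likewise, if the initial surfaces converge in $C^2_{loc}$ to a plane or to the empty set, then so do the flows.

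\begin{lemm}\label{cone}
Let $(L^i_t)_{-1<t<0}$ be solutions such that $\int_{L^i_t}\Phi$ converges to the same number for every $t$. Then a subsequence converges to a static union of Lagrangian planes through the origin, with integer multiplicities.
\end{lemm}
\begin{proof}
By \eqref{mono}, a subsequence converges to a self-similar Brakke flow, and the convergence is as varifolds at almost every time \cite{ilmanen}. By $(H)$, $\theta$ is a continuous function of the unoriented tangent plane. Hence the limit of $\int\theta^2\Phi$ does not depend on $t$. Formula \eqref{mono} with $\phi=\theta^2$ shows that $H\to0$ locally in $L^2$ of space-time, and then so does $x^{\bot}$. By \cite[Proposition 5.1]{neves} the limit is a union of special Lagrangian cones, which in $\C^2$ are planes.
\end{proof}

\begin{lemm}\label{gap}
Suppose that solutions converge to a Brakke flow whose Gaussian density at $(z,t_0)$ is less than two, where $t_0$ is later than the initial time. Then their curvature is uniformly bounded near $(z,t_0)$. In particular, singular points have density at least two.
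\end{lemm}
\begin{proof}
By monotonicity, all Gaussian ratios at small scales with centres near $(z,t_0)$ are at most $2-\varepsilon$. If the curvature were unbounded, point selection would give a non-flat smooth ancient solution all of whose ratios are at most $2-\varepsilon$. By Lemma \ref{cone} its blow-down is a single plane. Then \eqref{mono} shows that it is flat, a contradiction.
\end{proof}

\begin{lemm}\label{sep}
For each $\gamma\in(0,1]$ there is $d>0$ with the following property. Let $\ell$ be a line through $z$ and let $E\subset\R$. Suppose that $\dist(\beta_z,E)\leq\gamma/4$ at every point of $L_t\cap B_3(z)$ whose distance from $\ell$ is at least $d$. Then $\dist(\beta_z,E)\leq\gamma/3$ on $L_t\cap B_2(z)$.
\end{lemm}
\begin{proof}
Otherwise, by \eqref{beta}, some intrinsic ball of radius $\gamma/36$ lies within distance $d$ of $\ell$. By $(H)$ its area is at most $Cd$. But almost-calibrated Lagrangians satisfy an isoperimetric inequality \cite[Section 7]{neves}, so its area is at least $c\gamma^2$.
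\end{proof}

\section{Crossing Theorem}\label{crossing}

A \emph{crossing} is a union $P_+\cup P_-$ of affine Lagrangian planes, with angles $\theta_+>\theta_-$, which meet along a line $\ell$, the \emph{axis}. Suppose that $L^i_{t_0}$ converges in $C^2_{loc}$ to a crossing, and take $z\in\ell$. On each sheet, $\beta_z=\beta^i_\pm+o(1)$ for a constant $\beta^i_\pm$. After passing to a subsequence, define the \emph{collision time} $\sigma\in[-\infty,\infty]$ by
$$\lim(\beta^i_+-\beta^i_-)=2(\sigma-t_0)(\theta_+-\theta_-).$$
It does not depend on $z\in\ell$. By \eqref{beta}, it is the time at which the two values of $\beta_z$ would agree if the sheets stayed at rest.

\begin{thm}\label{cross}
Let $(L^i_t)_{0\leq t<T_i}$ be solutions with $T_i\to T<\infty$. Suppose that $L^i_0$ converges in $C^2_{loc}$ to a crossing with collision time $\sigma\neq0$. Then, along a subsequence, the curvature is uniformly bounded on compact subsets of $(\C^2\times[0,T])\setminus(\ell\times\{\sigma\})$, and one of the following holds.
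\begin{itemize}
\item[(a)] On these compact sets the flows converge to the static crossing.
\item[(b)] We have $0<\sigma<T$. The flows converge to the static crossing for $t<\sigma$, and to a smooth embedded flow for $t>\sigma$.
\end{itemize}
\end{thm}
\begin{proof}
Pass to a limiting Brakke flow, and let $t_*\in[0,T]$ be the largest time up to which it is the static crossing. For $t\leq t_*$ the convergence is smooth away from $\ell$. There, on the sheet near $P_\pm$, we have $\beta_z=\beta_\pm^i-2t\theta_\pm+o(1)$.

Fix $t_1\leq t_*$ with $t_1\neq\sigma$. At time $t_1$ these two values differ by at least some $\gamma\in(0,1]$. Let $\delta$ be small and $|t-t_1|\leq\delta$. At distance at least $C\sqrt\delta$ from $\ell$, the Gaussian ratios at scales up to $2\sqrt\delta$ are close to one, so $|H|\leq C/\sqrt\delta$ there. Thus, outside a $C'\sqrt\delta$-neighbourhood of $\ell$, the function $\beta_z$ on $B_3(z)$ is within $C'\sqrt\delta+o(1)$ of one of the two values.

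For small $\delta$, Lemma \ref{sep} shows that $L^i_t\cap B_2(z)$ is the disjoint union of two flows, on each of which $\beta_z$ is near one value. At the start of the time interval, and also at time $t_1$, each of them converges to a single plane. White's theorem bounds their curvature near time $t_1$, uniformly in $z\in\ell$. So the limit is smooth with bounded curvature near time $t_1$, and by uniqueness \cite{CY} it is static there.

It follows that either $t_*=T$, which gives (a), or $t_*=\sigma\in(0,T)$. In the second case, note that all Gaussian ratios of the crossing are at most two. If the limit had density two at a point $(x,t)$, equality would hold in \eqref{mono}. Then $x\in\ell$ and the limit would be static up to time $t$. So the density is less than two for $t>\sigma$, and also off the axis at $t=\sigma$. Lemma \ref{gap} gives (b).
\end{proof}

\begin{prop}\label{centre}
Let $(L^i_t)_{-1<t<0}$ be solutions, each singular at $(0,0)$. Suppose that they converge to a static pair of planes through the origin, with multiplicity one and different angles. Then the pair is a crossing, the convergence is smooth for $t<0$, and the collision time is $0$.
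\end{prop}
\begin{proof}
Away from $P_+\cap P_-$ the convergence is smooth up to time $0$. On each of the at most four components of this region, $\beta+2t\theta$ is a constant up to $o(1)$. Pass to a subsequence along which the differences of these constants converge in $[-\infty,\infty]$.

For all but finitely many $t_1\in(-1,0]$, the values of $\beta$ on $P_+$ at time $t_1$ stay away from those on $P_-$. Near such a time, Lemma \ref{sep} separates the flow into two parts, as in the previous proof, and the convergence is smooth. Hence there is only one constant on each plane, and at most one exceptional time. That time is $0$, because $(0,0)$ is singular.

Suppose the planes were transverse. Then $L^i_t$ would be transverse to $\partial B_1$ for $t\in[-1/2,0)$, so the two components of $L^i_{-1/2}\cap B_1$ would remain distinct up to time $0$. Each converges to one plane, so $(0,0)$ would not be singular.
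\end{proof}

Let $(0,0)$ be a teardrop singularity. All its tangent flows have the same set of angles \cite[Theorem A]{neves}, so Proposition \ref{centre} applies to each of them. Thus, for $t$ near $0$, the surface $L_t\cap B_{\sqrt{|t|}}$ consists of two nearly flat \emph{central sheets}, which vary continuously.

\begin{lemm}\label{barrier}
There is no ball $B$ about the origin in which, for all $t$ near $0$, the flow is a disjoint union of two flows containing one central sheet each. In particular, if the central sheets lie in different components of $L_{t_1}\cap B$, then $L_t$ is not transverse to $\partial B$ for all $t\in[t_1,0)$.
\end{lemm}
\begin{proof}
Each of the two flows would have a single plane as its tangent flow, and White's theorem would bound the curvature. Under the transversality assumption, the sets $L_t\cap\overline B$ form a trivial fibre bundle over $[t_1,0)$, so distinct components stay distinct.
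\end{proof}

\section{Graphical implies almost flat}\label{flat}

We work near the space-time origin. Let $q\in[1/2,1)$, $r_j=q^jr_0$, and $t_j=-r_j^2$. Given non-increasing radii $R_j$, put $Q_j=\overline B_{R_j}\times[t_j,t_{j+1}]$.

\begin{lemm}\label{tail}
There is a universal $\delta_1>0$ with the following property. Suppose that $|A|^2\leq\delta_1/|t|$ in $Q_0,\ldots,Q_n$, and that $r_0|A|\leq\eta_0$ in $B_{R_0}$ at time $t_0$. Let $\varepsilon\in(0,1)$. Then at $(x,t)\in Q_n$, with $t>t_n$ and $r=\sqrt{|t|}$,
$$r|A|\leq\eta_0\Big(\frac r{r_0}\Big)^{3/4}+C(\varepsilon)\sum_{j=0}^n\Big(\frac r{r_j}\Big)^{3/4}\exp\left(-\frac{((1-\varepsilon)R_j-|x|)_+^2}{4(t-t_j)}\right).$$
\end{lemm}
\begin{proof}
Where $A\neq0$ we have $(\partial_t-\Delta)|A|\leq C|A|^3$. So for small $\delta_1$ the function $|t|^{1/8}|A|$ is a subsolution. It is at most $\eta_0r_0^{-3/4}$ at time $t_0$, and at most $Cr_j^{-3/4}$ on the lateral boundary of $Q_j$.

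For a unit vector $e$ and $m\geq0$, the function $\exp(m\langle e,x\rangle+m^2t)$ is a supersolution on any mean curvature flow. Summing over a finite, sufficiently dense set of unit vectors gives a positive supersolution
$$\psi_j=\sum_e\exp\big(m_j(\langle e,x\rangle-(1-\varepsilon)R_j)+m_j^2(t-t_j)\big)$$
which is at least $1$ on the lateral boundary of $Q_j$. By the maximum principle,
$$|t|^{1/8}|A|\leq\eta_0r_0^{-3/4}+C\sum_j r_j^{-3/4}\psi_j.$$
At the given point, choose $m_j=((1-\varepsilon)R_j-|x|)_+/(2(t-t_j))$.
\end{proof}

From now on $q=1/2$, unless stated otherwise. We say that $L_t$ \emph{splits} in $B_R$ if $L_t\cap B_R$ consists of two sheets, each a graph of small slope over a Lagrangian plane.

Suppose that $L_{t_j}$ splits near the origin and is close to a crossing at scale $r_j$. Let $\Pi^j_\pm$ be the affine tangent planes at the points of the sheets nearest to the origin, and $\theta^j_\pm$ their angles. There are unitary coordinates in which these planes are parallel to
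$$e^{\pm i\lambda_j/2}\R\times e^{\pm i\varphi_j/2}\R,\qquad\lambda_j+\varphi_j=\theta^j_+-\theta^j_-,\quad|\lambda_j|\mbox{ small}.$$
The number $\lambda_j$ is a smooth function of the two planes.

Write the sheets as $y=\nabla f_\pm(x)$ and put $w=f_+-f_-$. Since $\partial_2^2w>0$, the set $\{\partial_2w=0\}$ is a curve parametrized by $s=x_1$. We call it the \emph{seam}, and we let $a(s)$ be the value of $w$ on it. The two points over a point of the seam differ by $a'(s)$ in the $y_1$ coordinate, and agree in the others. If the surface is close to a crossing at some scale near this point, then the collision time there is, up to a small error,
\begin{equation}\label{clock}
t_j-\frac{a(s)}{\theta_+-\theta_-}.
\end{equation}

Suppose that $L_{t_j}$ splits in $B_{Mr_j}$ with $r_j|A|\leq\eta$, where $M\geq1$ and $\eta M$ is small. Comparing the sheets with $\Pi^j_\pm$ gives
\begin{equation}\label{taylor}
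\begin{aligned}
a(s)&=a_j+h_jr_js+\tan(\lambda_j/2)s^2+O(\eta M^3r_j^2),\\
a'(s)&=h_jr_j+2\tan(\lambda_j/2)s+O(\eta M^2r_j).
\end{aligned}
\end{equation}
Here $a_j$ and $h_j$ are the coefficients computed from the planes. If $d_j=\max_\pm\dist(0,\Pi^j_\pm)/r_j$, then $|h_j|\leq Cd_j$. Let $\sigma_j=t_j-a_j/(\theta^j_+-\theta^j_-)$.

\begin{lemm}\label{boot}
Given $\vartheta_0>0$, there are constants $\gamma_0$, $M_*$, $C$, depending only on $\vartheta_0$ and $C_1$, with the following property. Let $M_j\geq M_*$ satisfy $2^{-1/10}\leq M_{j+1}/M_j\leq2^{1/10}$, and put $R_j=M_jr_j$. Suppose that $L_{t_0}$ splits in $B_{2R_0}$ with $r_0|A|\leq M_0^{-7}$, and that for $j\leq n$
\begin{equation}\label{cond}
\theta^j_+-\theta^j_-\geq\vartheta_0,\quad d_j\leq\gamma_0,\quad|\sigma_j|\leq\gamma_0r_j^2,\quad(|\lambda_j|+|h_j|)M_j^2\leq\gamma_0 .
\end{equation}
Then for $j\leq n$ the flow splits in $Q_j$, it has $|A|^2\leq\delta_1/|t|$ there, and
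\begin{equation}\label{seven}
r_j|A|\leq CM_j^{-7}\quad\mbox{in }B_{4R_j/5}\times[t_j,t_{j+1}].
\end{equation}
Moreover, in $B_{r_j}$ the planes $\Pi^{j+1}_\pm$ are within $CM_j^{-7}r_j$ of $\Pi^j_\pm$.
\end{lemm}
\begin{proof}
Assume inductively that $L_{t_j}$ splits in $B_{7R_j/5}$ with $r_j|A|\leq CM_j^{-7}$. Let $z\in \overline B_{R_j}$. By \eqref{taylor} and \eqref{cond}, the surface $r_j^{-1}(L_{t_j}-z)$ is close to the empty set, a plane, or a crossing, and the error tends to zero as $M_*\to\infty$. In the last case \eqref{clock} shows that, if $\gamma_0$ is small, the collision time is later than $-r_j^2/8$.

By Theorem \ref{cross} and compactness, the flow stays close to the same configuration until $t_{j+1}=-r_j^2/4$. So it splits in $Q_j$, with $|A|^2\leq\delta_1/|t|$.

Apply Lemma \ref{tail} with $\varepsilon=1/10$. For $|x|\leq4R_j/5$ and $i\leq j$, the $i$-th exponential is at most
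$$\exp(-M_i^2/400)\leq CM_i^{-7}\leq CM_j^{-7}(r_i/r_j)^{7/10}.$$
Since $7/10<3/4$, summation gives \eqref{seven}, with $C$ independent of $j$ and $M_*$. As $4R_j/5\geq7R_{j+1}/5$, the induction continues.

Finally, points move with speed $|H|$ and tangent planes turn with speed at most $C|\nabla H|$. Interior estimates give $|\nabla H|\leq CM_j^{-7}r_j^{-1}(t-t_j)^{-1/2}$ near the origin, and the last claim follows.
\end{proof}

The next result describes the flow at the collision time, when the gap between the sheets is small but known.

\begin{prop}\label{tip}
In the setting of Theorem \ref{cross}, suppose that there are nonzero numbers $\kappa_i\to0$ with
\begin{equation}\label{height}
y_1-\kappa_i\theta=o(\kappa_i)\quad\mbox{uniformly on compact subsets of space-time.}
\end{equation}
Let $(p_i,s_i)$ be a bounded sequence of points of the flows, with $\limsup s_i<T$ and $|A|(p_i,s_i)\geq c/|\kappa_i|$. Then, rescaled by $1/|\kappa_i|$ about $(p_i,s_i)$, the flows subconverge smoothly to a non-flat solution with $H=\pm e_1^{\bot}$.
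\end{prop}
\begin{proof}
By Theorem \ref{cross}, $s_i\to\sigma>0$. Move $(p_i,s_i)$ to the origin and put $r_0^2=s_i$. We first show that two sheets with different angles survive down to scale $|\kappa_i|$.

Let $\vartheta_0=(\theta_+-\theta_-)/2$. Fix a large $M_0$, and then a much larger $\Lambda$. For $r_j\geq\Lambda|\kappa_i|$ put
$$M_j=\min\{2^{j/10}M_0,\;(r_j/|\kappa_i|)^{1/10}\}.$$
For large $i$ the initial hypothesis of Lemma \ref{boot} holds, and so does \eqref{cond} for $j=0$. We verify \eqref{cond} by induction on $j$.

By the previous steps, the angles have changed by at most $C\sum M_l^{-7}\leq CM_0^{-7}$, which gives the first condition. By \eqref{height} and \eqref{seven}, both planes $\Pi^j_\pm$ lie, in $B_{r_j}$, within $C(|\kappa_i|+M_j^{-7}r_j)$ of $\{y_1=0\}$. Since they are Lagrangian, they contain $e_1$ up to a corresponding error. Hence $|\lambda_j|+|h_j|\leq CM_j^{-7}$, which gives the last condition.

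Thus $L_{t_j}$ is as close as we wish to a crossing at scale $r_j$. By the previous step its axis is at bounded distance, and its collision time is not close to $t_j$. If the second or third condition failed, Theorem \ref{cross} and compactness would give $|A|(0,0)\leq C/r_j$. This is impossible when $\Lambda$ is large, and the induction is complete.

Now rescale by $1/|\kappa_i|$ and pass to an ancient Brakke flow. Its Gaussian ratios are at most two, by monotonicity from the initial crossing. By \eqref{height}, $y_1$ is bounded on it. At a time comparable to $-\Lambda^2$ it contains two sheets with different angles, so by \eqref{height} $y_1$ is not constant at that time.

Suppose it had a point of density two. It would then be self-similar about that point at all earlier times. The bounded function $y_1$ would be constant at those times, hence at all times, a contradiction. By Lemma \ref{gap} the convergence is therefore smooth. In the limit $\theta\mp y_1$ is constant, so $H=J\nabla\theta=\mp e_1^{\bot}$.
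\end{proof}

\section{Proof of main theorem}\label{main}

Let $(0,0)$ be a teardrop singularity. Add a constant to $\theta$ so that the tangent flows have angles $\pm\vartheta$. By Proposition \ref{centre}, $\theta^j_\pm\to\pm\vartheta$, and $\lambda_j$, $h_j$, $d_j$, and $\sigma_j/r_j^2$ all tend to zero.

\subsection{A dichotomy}
Put $c_j=|\lambda_j|+|h_j|$ and
$$e_j=\sup_{i\geq0}\,c_i\,2^{-|i-j|/5},\qquad M_j=\min\{2^{j/10}M_*,\;(\gamma_0/e_j)^{1/2}\}.$$
If $r_0$ is small, Lemma \ref{boot} applies for every $n$. Since $d_jr_j\to0$, we can sum the motion of the planes from step $j$ onwards. This gives
\begin{equation}\label{drift}
d_j+|h_j|+|\lambda_{j+1}-\lambda_j|\leq CM_j^{-7}.
\end{equation}

\begin{lemm}\label{dich}
One of the following holds.
\begin{itemize}
\item[(A)] $e_j\leq Cr_j^{1/5}$, and hence $R_j\geq cr_j^{9/10}$.
\item[(B)] For large $j$ we have $\lambda_j\neq0$, $M_j$ is comparable to $|\lambda_j|^{-1/2}$, and
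$d_j+|\lambda_{j+1}-\lambda_j|\leq C|\lambda_j|^{7/2}$.
\end{itemize}
\end{lemm}
\begin{proof}
The sequence $2^{j/5}e_j$ is non-decreasing. If it is bounded, (A) holds. Otherwise $M_j=(\gamma_0/e_j)^{1/2}$ for large $j$, and the index $i=i(j)$ which attains the supremum in $e_j$ tends to infinity. At this index $e_i=c_i$. By \eqref{drift},
$$|\lambda_{i\pm1}|\geq c_i-Cc_i^{7/2}>2^{-1/5}c_i.$$
If $i\neq j$, the neighbour of $i$ on the side of $j$ would give a larger term in the supremum. So $e_j=c_j$, and \eqref{drift} gives (B).
\end{proof}

\begin{rmk}\label{crit}
The same proof gives a criterion for (B). Fix $\gamma\leq\gamma_0$. Suppose that the first three conditions in \eqref{cond} hold for all $j$, that $\lambda_0\neq0$, and that $\sup c_j$ is small enough in terms of $\gamma$, $\vartheta_0$, and $C_1$. Suppose also that the initial hypothesis of Lemma \ref{boot} holds with $M_0=(\gamma/e_0)^{1/2}$. Then we may take $M_j=(\gamma/e_j)^{1/2}$ for every $j$. The argument gives $e_j=c_j$ and $\lambda_{j+1}/\lambda_j\geq2^{-1/10}$ for every $j$, which excludes (A).
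\end{rmk}

\subsection{The degenerate case}
Assume (A). We start with an observation. Suppose that $|A|^2\leq\delta_1/|t|$ in cylinders $Q_j$, $j_1\leq j\leq n$, with radii $R_j\geq cr_j^{9/10}$. Then, for every $m$ and $\varepsilon$,
\begin{equation}\label{smooth}
|\nabla^mA|\leq C\quad\mbox{in }B_{(1-\varepsilon)R_j}\times[t_j,t_{j+1}].
\end{equation}
Here $C$ depends on $m$, $\varepsilon$, $c$ and on the bounds at time $t_{j_1}$, but not otherwise on $j_1$ or $n$.

Indeed, in the smaller cylinders the $j$-th barrier in Lemma \ref{tail} is smaller than any power of $r_j$. So first $|A|\leq C|t|^{-1/8}$. Then $(\partial_t-\Delta)|A|\leq C|t|^{-1/4}|A|$, and since the coefficient is integrable, the same barriers give $|A|\leq C$. Inductively, $(\partial_t-\Delta)|\nabla^mA|\leq C(1+|\nabla^mA|)$, with lateral values $O(r_j^{-m-1})$, and the barriers apply again. At each stage the radii are reduced slightly.

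By \eqref{smooth} the planes $\Pi^j_\pm$ converge. In the limiting coordinates, $f_\pm$ and the function $a(s,t)$ have bounded derivatives of all orders, and $\partial_ta=\theta_+-\theta_-$. The limits
$$b_m=\lim_{t\to0}\partial_s^ma(0,t)/m!$$
exist, and $b_0=b_1=b_2=0$. Let $k\in\{2,3,\ldots,\infty\}$ be such that $b=b_{k+1}$ is the first one that is not zero. For finite $k$,
\begin{equation}\label{jet}
\begin{aligned}
a(s,t)&=2\vartheta t+bs^{k+1}+O(t^2+|ts|+|s|^{k+2}),\\
\partial_sa&=(k+1)bs^k+O(|t|+|s|^{k+1}),\qquad\partial_s^2a=O(|t|+|s|^{k-1}).
\end{aligned}
\end{equation}
If $k=\infty$, these hold with any finite $k$ and $b=0$.

We claim that for some $\gamma>0$ the flow splits, and \eqref{smooth} and \eqref{jet} hold, in the larger balls of radius $\gamma|t|^{1/(k+1)}$. Take $j_1$ large and $R_j=\gamma r_j^{2/(k+1)}$ for $j\geq j_1$, where $\gamma$ is chosen so that $R_{j_1}$ is a quarter of the radius given by (A). Then $\gamma\to0$ as $j_1\to\infty$.

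Suppose that the flow splits with $|A|^2\leq\delta_1/|t|$ in $Q_j$ for $j<n$. Then \eqref{smooth}, and hence \eqref{jet}, hold at time $t_n$ in a ball larger than $B_{R_n}$ by a fixed factor. Their constants do not depend on $j_1$ or $n$. Along the seam we get $\partial_sa=o(r_n)$, and by \eqref{clock} all collision times are small multiples of $r_n^2$. As in Lemma \ref{boot}, Theorem \ref{cross} extends the conclusion to $Q_n$. This proves the claim.

Suppose that $k=\infty$, and that $|H|\leq C|t|^{-a}$ near the origin for some $a<1$. After time $t$, points near the origin move by at most $C|t|^{1-a}$. For a large finite $k$ this is much less than $R=\gamma|t|^{1/(k+1)}$. So at all later times the flow in $B_{R/2}$ is made of points of the two sheets of $L_t\cap B_R$. This contradicts Lemma \ref{barrier}. Hence $k=\infty$ gives alternative (iii), and from now on $k$ is finite.

\subsection{The front}
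In case (B), interpolate $\lambda_j$ linearly in $\log|t|$ to get a function $\lambda(t)$, and put $k=1$ and $b=\lambda(t)/2$. In both cases define
$$D(t)=\Big(\frac{2\vartheta|t|}{|b|}\Big)^{1/(k+1)},\qquad v(t)=\frac{D(t)}{(k+1)|t|}.$$
These will be the position and the speed of the tip. Note that $D\to0$, while $D/\sqrt{|t|}$ and $v\sqrt{|t|}$ tend to infinity.

\begin{lemm}\label{front}
Let $s_i\to0$ be negative times, put $r=\sqrt{|s_i|}$ and $D=D(s_i)$, and let $|z_i|=O(D)$. Rescale the flow by $1/r$ about $(z_i,0)$. Then, along a subsequence, at a fixed early time the rescaled surfaces converge smoothly to the empty set, a plane, or a crossing.

In the last case $z_i$ is within $O(r)$ of the point of the seam with parameter $(\varsigma+o(1))D$, for some $\varsigma\in\R$, and the rescaled collision time is $-\mathrm{sign}(b)\varsigma^{k+1}$. If $\varsigma\neq0$, then \eqref{height} holds for the rescaled flows in suitable unitary coordinates, with $\kappa_i=\kappa/r$ and $|\kappa|\,v(s_i)\to|\varsigma|^k$.
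\end{lemm}
\begin{proof}
Choose a time $t_j$ comparable to $\Lambda s_i$, with $\Lambda$ so large that $z_i$ lies well inside the ball in which $L_{t_j}$ is known to split. The claims about the limit and the collision time follow from \eqref{clock}, together with \eqref{taylor} or \eqref{jet}. (The rescaled times $t_j/r^2$ converge along a subsequence.)

Let $s$ be the parameter on the seam, and put $\kappa=a'(s)/(2\vartheta)$. Then $|\kappa|v\to|\varsigma|^k$. We claim that at time $t_j$ we have $y_1-\kappa\theta=o(\kappa)$ in $B_{M'r}(z_i)$, where $M'$ is a positive power of $r/|\kappa|$.

In case (B) use the coordinates of step $j$, translated in the $x_1$ direction, and put $M'=M_j^{1/2}$. Before the translation, \eqref{seven} and \eqref{drift} give $y_1=\pm\tan(\lambda_j/2)x_1+O(M_j^{-5}r)$ on the sheets. Since $\theta=\pm\vartheta+o(1)$, and $|\kappa|$ is comparable to $r/M_j$, the claim follows.

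In case (A) use coordinates which diagonalize the tangent planes at the two points over $s$, centred at their midpoint. These coordinates are $o(1)$-close to the previous ones, and the smaller angle between the two planes is $O(\partial_s^2a)=O(|s|^{k-1})$. So on the sheets
$$y_1=\pm(1+o(1))\kappa\vartheta+O\big(|s|^{k-1}M'r+(M'r)^2\big).$$
With $M'=r^{-1/(2k+2)}$ the error is $o(|s|^k)=o(\kappa)$, as claimed.

Finally, $|y_1-\kappa\theta|$ is a subsolution with linear growth. By the monotonicity formula, at later times and within distance $O(r)$ of $z_i$ it is at most $o(\kappa)+Cr\exp(-M'^2/C)=o(\kappa)$.
\end{proof}

Suppose that $k$ is odd and $b<0$. Then all collision times on $\partial B_{D}$ are positive. By Theorem \ref{cross} the flow stays transverse to this sphere until time $0$, starting from a time at which it splits in $B_D$. This contradicts Lemma \ref{barrier}. If $k$ is even we may reverse $s$. So we assume that $b>0$.

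\begin{prop}\label{rate}
For small $\rho$, the origin is the only singular point in $\overline B_\rho$, we have $|A|\leq Cv(t)$ in $\overline B_\rho$, and $\M(t)/v(t)\to1$. The blow-ups are as stated in Theorem A. Moreover, for each $t$ near $0$ there is $p\in L_t$ with
\begin{equation}\label{energy}
|p|=(1+o(1))D(t),\qquad\int_{L_t\cap B_{1/v}(p)}|H|^2\geq c>0.
\end{equation}
\end{prop}
\begin{proof}
Let $(z_i,s_i')\to(0,0)$ be points of the flow. If $|z_i|\leq D(s_i')$ put $s_i=s_i'$. Otherwise choose $s_i<s_i'$ with $D(s_i)=|z_i|$. Suppose that $\sqrt{|s_i|}\,|A|(z_i,s_i')\to\infty$. By Lemma \ref{front} and Theorem \ref{cross}, the rescaled points converge to the axis of a crossing at its collision time. This forces
\begin{equation}\label{atfront}
\varsigma^{k+1}=1,\qquad s_i'/s_i\to1.
\end{equation}

If other singular points accumulated at the origin, we could choose such a sequence with $s_i'/s_i\to0$. So the origin is isolated. If $|A|(z_i,s_i')\geq cv(s_i')$, then \eqref{atfront} holds and Proposition \ref{tip} applies with $|\kappa|v\to1$. This gives the statement about blow-ups, the bound $|A|\leq Cv$, and $\limsup\M/v\leq1$.

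For the lower bound, fix $\delta\in(0,1/2)$. We claim that, for $t$ near $0$, the function $|x|$ has a critical point on $L_t$ in the shell $(1-\delta)D\leq|x|\leq(1+\delta)D$. Suppose this fails at times $s_i\to0$, and let $B=B_{(1+\delta)D}$.

By Lemma \ref{front} and Theorem \ref{cross}, $L_{s_i}$ splits in $B_{(1-\delta)D}$. Since there is no critical point in the shell, the central sheets lie in different components of $L_{s_i}\cap B$. The same results show that, at distances from the seam which are large compared with $r$, the two sheets remain graphs up to time $0$.

Apply Theorem \ref{cross} at the two points where the seam meets $\partial B$. Suppose that (b) holds at one of them. Then $s_i$ is later than the collision time, so the limit of $L_{s_i}$ is smooth and embedded. It lies in $\{y_1=0\}$ and is Lagrangian, so it is the product of $\R e_1$ with an embedded plane curve. This curve has four ends, which lie alternately near $P_+$ and $P_-$. Its two unbounded arcs are disjoint, so each of them joins $P_+$ to $P_-$. Then the central sheets are connected in $B$, which is false.

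Hence (a) holds at both points. Neither collision time lies in the rescaled interval $[-1,0]$. So $L_t$ is transverse to $\partial B$ for all $t\in[s_i,0)$, contradicting Lemma \ref{barrier}. The claim follows.

Let $p$ be such a critical point. Away from the seam the radial direction is almost tangent, so $p$ is within $O(r)$ of the seam. In the coordinates of Lemma \ref{front}, $e_1$ is then almost normal at $p$, and $|\nabla y_1|(p)\to1$. Since $y_1=O(\kappa)$, there is a point within distance $C|\kappa|$ of $p$ at which $|A|\geq c/|\kappa|$. By the first part of the proof, \eqref{atfront} holds and the blow-up at $p$ is smooth with $H=\pm e_1^{\bot}$. Therefore $|H|(p)=(1+o(1))v$, and \eqref{energy} holds.
\end{proof}

In case (A), $v$ is a constant multiple of $|t|^{-k/(k+1)}$, which is (ii). If $k$ is odd, then by \eqref{taylor} or \eqref{jet} the function $a'$ changes sign along the seam. A zero of $a'$ is a double point. It remains to compute $v$ in case (B).

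\subsection{The iterated logarithm}
Assume (B) and put
$$\tau=-\log|t|,\qquad N(\tau)=\frac{\vartheta}{\lambda}=\frac{D^2}{4|t|},\qquad\mbox{so that}\quad v=\sqrt{N/|t|}.$$
We must show that $N/\log\tau\to1$. We know that $N\to\infty$ and, by Lemma \ref{dich}, that $N'\to0$. In what follows $\delta>0$ is arbitrarily small, and each estimate holds once $\tau$ is large in terms of $\delta$.

\smallskip\noindent\emph{Step 1: the tail.} In $B_{(1-\delta)D}$ the flow splits and
\begin{equation}\label{sharp}
\sqrt{|t|}\,|A|\leq\exp\Big(\frac{|x|^2}{4|t|}-(1-\delta)N\Big).
\end{equation}
Indeed, let $\delta'\ll\delta$. By Lemma \ref{front} and Theorem \ref{cross}, the flow splits in $B_{(1-\delta')D}$ with $|A|^2\leq\delta_1/|t|$. Apply Lemma \ref{tail} with $q=1-\delta'$, $\varepsilon=\delta'$, $R_j=(1-3\delta')D(t_j)$, and a late starting time. Use the elementary inequality
$$\frac{(R-|x|)_+^2}{t-t_j}\geq\frac{R^2}{|t_j|}-\frac{|x|^2}{|t|}.$$
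Since $N'\to0$, the values of $e^{-N}$ at times $t_j$ and $t$ differ by a factor of at most $(r_j/r)^{1/5}$. So the sum converges, the initial term is negligible, and \eqref{sharp} follows.

\smallskip\noindent\emph{Step 2: the upper bound.} As in the proof of \eqref{drift}, estimate \eqref{sharp} gives
\begin{equation}\label{slow}
d_j\leq e^{-(1-\delta)N},\qquad|N'|\leq e^{-(1-\delta)N}.
\end{equation}
Hence $e^{(1-\delta)N}$ has bounded derivative, and $\limsup N/\log\tau\leq1$.

\smallskip\noindent\emph{Step 3: two monotone quantities.} Put
$$\E(\tau)=\int_{L_t}\Phi-2,\qquad V(\tau)=\int_{L_t}\theta^2\Phi.$$
Both are non-increasing and non-negative. By \eqref{mono} and \eqref{energy},
\begin{equation}\label{flux}
-V'\geq2|t|\int_{L_t}|H|^2\Phi\geq e^{-(1+\delta)N}.
\end{equation}

Apply \eqref{sharp} with a parameter much smaller than $\delta$. In $B_{(1-\delta/3)D}$ each sheet is then a graph over its central tangent plane, with small slope, and the slope is at most $\exp(|x|^2/4|t|-(1-\delta/2)N)$. The exponential growth of this bound is cancelled by $\Phi$. Also, $\Phi$ does not decrease under orthogonal projection to a linear plane. Estimating the rest of $L_t$ by $(H)$, we obtain
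\begin{equation}\label{upper}
\E\leq e^{-(1-\delta)N}.
\end{equation}

In $B_{D/2}$, by \eqref{sharp} and \eqref{slow}, the rescaled sheets are within $e^{-N/2}$ in $C^1$ of two linear planes $P_\pm(\tau)$. If $\theta_\pm(\tau)$ are their angles, then
\begin{equation}\label{V}
V=\theta_+(\tau)^2+\theta_-(\tau)^2+O(e^{-N/5}).
\end{equation}

By \eqref{flux} and \eqref{upper}, the function $\E^{(1+\delta)/(1-\delta)}$ is integrable. Since it is monotone,
\begin{equation}\label{decay}
\E(\tau)\leq C\tau^{-(1-\delta)/(1+\delta)}.
\end{equation}

\smallskip\noindent\emph{Step 4: the lower bound.} Fix a large $\tau$, and let $N=N(\tau)$ and $S=e^{(1-\delta)N}$. By \eqref{slow}, applied with $\delta/2$, the function $N$ changes by $o(1)$ on $[\tau,\tau+S]$. By \eqref{flux}, $V$ drops by at least $ce^{-2\delta N}$ on this interval. By \eqref{V}, the pairs $P_\pm(\tau)$ and $P_\pm(\tau+S)$ are then at distance at least $ce^{-2\delta N}$.

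A pair of distinct planes is determined, with Lipschitz dependence, by its low moments in small balls that lie away from the intersection. By compactness, there is therefore a function $\phi$, taken from a fixed finite family in $C^\infty_c(\C^2)$, such that
$$I=\int_{\widehat L}\phi\,\widehat\Phi,\qquad\widehat L=|t|^{-1/2}L_t,\quad\widehat\Phi=\Phi(\cdot,-1),$$
changes by at least $ce^{-2\delta N}$ between $\tau$ and $\tau+S$.

The surfaces $\widehat L$ move with normal velocity $W=H+x^{\bot}/2$. With $\|W\|^2=\int_{\widehat L}|W|^2\widehat\Phi$, we have
$$\E'=-\|W\|^2,\qquad|I'|\leq C(\|W\|+\|W\|^2).$$
The Cauchy--Schwarz inequality gives $\sqrt{S\,\E(\tau)}+\E(\tau)\geq ce^{-2\delta N}$, and so
$$\E(\tau)\geq ce^{-(1+3\delta)N(\tau)}.$$
Together with \eqref{decay}, this shows that $\liminf N/\log\tau\geq1$.

\smallskip
Thus case (B) gives (i). The three alternatives exclude one another, and Theorem A is proved. \qed

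\section{An example}\label{example}

We now prove Theorem B. Fix a small $\vartheta$, put $\alpha=\tan\vartheta$, and let $\Sigma$ be the translator \eqref{jlt}. It has bounded geometry, $|\theta|<\vartheta$, and $y_1=-\theta$. The reflections $u_1\mapsto-u_1$ and $u_2\mapsto-u_2$ are induced by
$$(z_1,z_2)\mapsto(z_1,-z_2)\quad\mbox{and}\quad(z_1,z_2)\mapsto(\bar z_1,-\bar z_2).$$
The curve $\Gamma$ approaches its asymptotes at a Gaussian rate. Hence, where $x_1$ is large and positive, $\Sigma$ consists of two graphs with potentials
$$f_\pm=\pm\big(\mathrm{const}-\vartheta x_1+\alpha x_2^2/2\big)+O(e^{-c|x|}),$$
and the same error bound holds for derivatives.

Choose a smooth function $g$ with $g(s)=s$ outside $[1,5]$ and exactly two critical points. The first is a maximum at $s=2$, near which $g=g(2)-(s-2)^2$, with $g(2)>0$. The second is a minimum at $s=3$, with $g(3)<0$. Let $\chi$ be an even cutoff function equal to $1$ on $[-1,1]$, and put
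$$\psi(x)=\vartheta\,(x_1-g(x_1))\,\chi(x_2).$$
For large $n$, let $L^n$ be obtained from $\Sigma$ by replacing $f_\pm$ with $f_\pm\pm n\psi(x/n)$. It is an immersed plane with the same symmetries, and $|\theta|\leq\vartheta+O(1/n)$.

Let $(L_t)_{0\leq t<T}$ be the maximal flow with bounded curvature that starts at $L^n$. It satisfies $(H)$ uniformly in $n$, and by uniqueness \cite{CY} it keeps the symmetries. For $s>0$, the surfaces $n^{-1/2}(L^n-nse_1)$ converge to a crossing. By \eqref{clock} its collision time is $g(s)$.

\begin{lemm}
We have $T\leq Cn$, and $|y_2|\geq\alpha|x_2|/2$ on $L_t$.
\end{lemm}
\begin{proof}
The functions $y_2\pm\alpha x_2/2$ are initially non-negative on $\{u_1\geq0\}$. By symmetry they vanish on $\{u_1=0\}$ at all times. The maximum principle gives the second claim.

Likewise, for a small $c>0$ independent of $n$, we have $\theta+cy_1\geq0$ on $\{u_2\geq0\}$ at all times, with equality on $\{u_2=0\}$. By symmetry, the point $u=0$ stays on the $x_1$-axis, has $\theta=0$, and has $\partial/\partial u_2$ pointing in the direction of decreasing $y_1$. At this point, therefore,
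$$\langle H,e_1\rangle=-\partial\theta/\partial y_1\geq c.$$
If $T>3n/c$, this point passes through $3ne_1$ before time $3n/c$. But $g(3)<0$, so by Theorem \ref{cross} the angle near $3ne_1$ stays close to $\pm\vartheta$ until then.
\end{proof}

\begin{lemm}
There is a singular point $(z,T)$. As $n\to\infty$, we have $T/n\to g(2)$, $z/n\to2e_1$, and the distance from $z$ to the $x_1$-axis tends to zero. The Gaussian ratios centred at $(z,T)$ lie between $2$ and $2+o(1)$.
\end{lemm}
\begin{proof}
Near spatial infinity, $L^n$ is locally close to the empty set, to a plane, or to two disjoint planes. By Lemma \ref{gap} the curvature stays bounded there, so there is a singular point $(z,T)$. Let $\Theta$ be the Gaussian ratio of $L^n$ centred at $(z,T)$. Then $\Theta\geq2$.

Suppose that $x_1(z)\leq n/2$, and put $R^2=\Lambda(n+|z|)$ with $\Lambda$ large. Then $\Theta$ differs from the corresponding ratio of $\Sigma$ by $O(e^{-cR^2})$. The latter is at most the ratio of the translating flow at time $T-R^2$. At that time the tip is at distance at least $R^2/2$ behind $z$. So, up to an error $O(e^{-cR^2})$, this is the ratio of two planes at heights $y_1=\pm\vartheta$, which is at most $2-cR^{-2}$. Thus $\Theta<2$, a contradiction.

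Hence $x_1(z)>n/2$. In $\{x_1\geq n/4\}$ the two sheets have $|A|\leq Cn^{-2}$. If $\delta_\pm$ are their distances from $z$, then
$$\Theta=e^{-\delta_+^2/4T}+e^{-\delta_-^2/4T}+O(\sqrt T\,n^{-2}).$$
So $\Theta\leq2+o(1)$, and $\delta_\pm^2\leq CT^{3/2}n^{-2}\to0$. Both sheets pass within $o(1)$ of $z$. This forces $z$ to be within $o(1)$ of the $x_1$-axis, and $g'(x_1(z)/n)\to0$. Theorem \ref{cross} excludes the critical point $3$, and it shows that $T/n\to g(2)$.
\end{proof}

Let $\mathcal C$ be the compact family of crossings
$$\R\times\big(e^{i\varphi}\R\cup e^{-i\varphi}\R\big),\qquad\alpha/2\leq\tan\varphi\leq\alpha.$$

\begin{lemm}
For any scales $r_n\leq\sqrt T$, the flows rescaled by $1/r_n$ about $(z,T)$ subconverge on $(-1,0)$ to an element of $\mathcal C$.
\end{lemm}
\begin{proof}
By Lemma \ref{cone} every limit is a pair of planes, and for $r_n=\sqrt T$ it lies in $\mathcal C$. Suppose the claim fails. By continuity in the scale, we can choose $r_n$ so that the limit is close to $\mathcal C$ but not in it, while the limits at all larger scales are close to $\mathcal C$. By Proposition \ref{centre} these limits are crossings, and their axes are close to $\R e_1$.

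Let $d$ be the distance from $z$ to the $x_1$-axis, and suppose that $d/r_n$ does not tend to zero. Some mirror image of $z$ is a singular point whose displacement from $z$ is orthogonal to $e_1$ and has length comparable to $d$. At scale $\max\{d,r_n\}$ it gives a point of density two off the axis of a crossing, which is impossible.

So $d=o(r_n)$, and the limit at scale $r_n$ has both symmetries. It is therefore of the form $\R\times(e^{i\varphi}\R\cup e^{-i\varphi}\R)$. The bounds $|y_2|\geq\alpha|x_2|/2$ and $|\theta|\leq\vartheta+o(1)$ show that it lies in $\mathcal C$, a contradiction.
\end{proof}

Thus $(z,T)$ is a teardrop singularity for large $n$. We check the criterion of Remark \ref{crit}, with centre $(z,T)$, $r_0=\sqrt T$, and $\vartheta_0=\arctan(\alpha/2)$. By the last lemma and Proposition \ref{centre}, the first three conditions in \eqref{cond} hold for all $j$, and $\sup c_j\to0$ as $n\to\infty$.

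At the initial time, in a ball of radius $cn$ about $z$, the two sheets are within $O(e^{-cn})$ of two planes, because $g$ is quadratic near $2$. For these planes $|\lambda_0|$ is comparable to $1/n$. Hence $M_0=(\gamma/e_0)^{1/2}\leq C\sqrt{\gamma n}$. If $\gamma$ is a small constant, then $B_{2M_0r_0}(z)$ lies in that ball, and $r_0|A|\leq M_0^{-7}$ there.

So case (B) holds, and the singularity obeys law (i). Since $\vartheta$ was arbitrarily small, Theorem B is proved. \qed

\begin{thebibliography}{99}

\bibitem{AV} S. Angenent and J. J. L. Vel\'azquez, Asymptotic shape of cusp singularities in curve shortening. {\bf Duke Math. J. 77} (1995), 71--110.

\bibitem{CY} B.-L. Chen and L. Yin, Uniqueness and pseudolocality theorems of the mean curvature flow. {\bf Comm. Anal. Geom. 15} (2007), 435--490.

\bibitem{class} Classification of Lagrangian translators with a two-plane blow-down. Preprint, arXiv:2612.14309.

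\bibitem{ecker} K. Ecker, Regularity Theory for Mean Curvature Flow. Birkh\"auser, 2004.

\bibitem{huisken} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow. {\bf J. Differential Geom. 31} (1990), 285--299.

\bibitem{ilmanen} T. Ilmanen, Elliptic regularization and partial regularity for motion by mean curvature. {\bf Mem. Amer. Math. Soc. 108} (1994).

\bibitem{joyce} D. Joyce, Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow. {\bf EMS Surv. Math. Sci. 2} (2015), 1--62.

\bibitem{JLT} D. Joyce, Y.-I. Lee, and M.-P. Tsui, Self-similar solutions and translating solitons for Lagrangian mean curvature flow. {\bf J. Differential Geom. 84} (2010), 127--161.

\bibitem{LSS1} J. D. Lotay, F. Schulze, and G. Sz\'ekelyhidi, Ancient solutions and translators of Lagrangian mean curvature flow. {\bf Publ. Math. IH\'ES 140} (2024); arXiv:2204.13836.

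\bibitem{LSS2} J. D. Lotay, F. Schulze, and G. Sz\'ekelyhidi, Neck pinches along the Lagrangian mean curvature flow of surfaces. Preprint, arXiv:2208.11054.

\bibitem{MZ} F. Merle and H. Zaag, Optimal estimates for blowup rate and behavior for nonlinear heat equations. {\bf Comm. Pure Appl. Math. 51} (1998), 139--196.

\bibitem{neves} A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class case. {\bf Invent. Math. 168} (2007), 449--484.

\bibitem{NT} A. Neves and G. Tian, Translating solutions to Lagrangian mean curvature flow. {\bf Trans. Amer. Math. Soc. 365} (2013); arXiv:0711.4341.

\bibitem{SS} M. Stolarski and W.-B. Su, Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics. Preprint, arXiv:2607.03152.

\bibitem{sz} G. Sz\'ekelyhidi, Generic neck pinch singularities along 2D Lagrangian mean curvature flow. Preprint, arXiv:2602.15771.

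\bibitem{white} B. White, A local regularity theorem for mean curvature flow. {\bf Ann. of Math. 161} (2005), 1487--1519.

\end{thebibliography}

\end{document}
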